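\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}_{\psi_n^\alpha}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Wr}{\operatorname{Wr}}

\begin{document}
\title[Wronskians and Perelomov's problem]{Wronskians, Fuchsian orbits and the converse in Perelomov's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abreu and Speckbacher found necessary conditions, in terms of the covolume, for a system of coherent states labelled by a Fuchsian group to be a frame or a Riesz sequence. We prove that the strict forms of these conditions, corrected for stabilizers, are necessary and sufficient for every finite combination of weight vectors, and we also characterize completeness. This determines the Fuchsian orbits of sampling, interpolation and uniqueness for all Laguerre wavelets and all hyperbolic Landau levels. The proof rests on a sharp Pl\"ucker-type inequality for automorphic forms with values in an ultrapower of the regular representation. We also show that no set at all is both sampling and interpolating for these spaces, and that for every non-analytic Laguerre wavelet the Nyquist rate fails on general discrete sets.
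\end{abstract}

\maketitle

\section{Introduction}

A count of dimensions can show that a system of coherent states is too sparse to be complete, or too dense to be independent. It cannot show that a given system on the favourable side of the threshold has the expected property. In the hyperbolic plane that step has been taken for the vector of lowest weight, where one can multiply and divide holomorphic functions with prescribed zeros.

In this paper we take it for every weight vector of the projective holomorphic discrete series of $PSL(2,\mathbb R)$, for all finite combinations of these vectors, and for every Fuchsian group of finite covolume.

\subsection{Perelomov's problem}

Perelomov asked whether the basis properties of coherent states labelled by a discrete group are governed by the volume of a fundamental domain $\Omega$ \cite{P72}, and he studied the lowest weight vector in \cite{P73}. This vector corresponds to the Cauchy wavelet $\psi_0^\alpha$ and to point evaluations in a Bergman space. Here the answer is known. Frames and Riesz sequences are described by Seip's density theorems \cite{Seip} and the lattice point estimates of Kelly-Lyth \cite{KL}, and completeness, including the critical case, by a theorem of Jones \cite{Jones}. See \cite[Section 9]{RV} for an account.

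The higher weight vectors correspond to the Laguerre wavelets $\psi_n^\alpha$, whose phase spaces include the hyperbolic Landau levels. Improving on \cite{ABGM}, Abreu and Speckbacher \cite{AS} proved that $|\Omega|\le 4\pi/\alpha$ is necessary for frames and that $|\Omega|\ge4\pi/\alpha$ is necessary for Riesz sequences. The threshold is the one conjectured by Seip for wavelets, as recounted in \cite{AS}. Necessary conditions for general discrete series are given in \cite{Bekka,RV}, and with stabilizers in \cite{CV,V}. In the opposite direction, \cite{Bekka,RV} show that \emph{some} vector generates a frame or a Riesz sequence. As noted in \cite{AS}, a sufficient condition for a \emph{given} vector was missing. We know of no earlier sharp one for any $n\ge1$.

\subsection{The Euclidean analogue}

In the plane, the corresponding question concerns Gabor systems with Hermite windows. Faulhuber and Petersen \cite{FP} recently determined the frame set of the first Hermite function (for rational lattices see also \cite{LST}). Lemvig \cite{Lem} extended their method to show that a polynomial times a Gaussian generates a frame over every rectangular lattice of irrational density greater than one. For rational densities there are exceptions. We shall see that the hyperbolic plane has none.

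\subsection{Wronskians in negative curvature}

We take from \cite{FP,Lem} the following idea. If $N$ holomorphic functions satisfy a common linear condition on their derivatives at a point, then their Wronskian vanishes there to order $N-O(1)$. One then counts zeros and lets $N\to\infty$.

In the hyperbolic plane this count is too weak. The Wronskian of $N$ automorphic forms of weight $t$ has weight $Nt+N(N-1)$, and the quadratic term leaves room for far too many zeros. Our main observation is that for forms with values in the regular representation, or in its ultrapower, the curvature of the $N$-th osculating curve absorbs the quadratic term and leaves exactly the von Neumann dimension (Proposition~\ref{prop:pl}). The proof combines the classical Pl\"ucker formula \cite[Chapter 2]{GH} with the fact that the hyperbolic area form has a bounded primitive, as in the arguments of McKean \cite{McK} and Gromov \cite{Gro}.

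\subsection{Outline}

Section 2 states the results. Section 3 collects what we need about Bergman spaces, von Neumann dimension and ultrapowers. The proofs are in Section 4.

\section{Results}

Write $z=x+iy\in\C^+$, $d\mu=y^{-2}dxdy$ and $\widehat f(\xi)=\int f(t)e^{-i\xi t}dt$. For $\alpha>0$ and $n\in\mathbb N_0$, define $\psi_n^\alpha$ in the Hardy space $\mathcal H^2(\C^+)$ by
$$\widehat{\psi_n^\alpha}(\xi)=\xi^{\alpha/2}e^{-\xi}L_n^\alpha(2\xi),\quad \xi>0,\qquad L_n^\alpha(t)=\sum_{k=0}^n\binom{n+\alpha}{n-k}\frac{(-t)^k}{k!}.$$
Let $\pi(z)\psi(t)=y^{-1/2}\psi((t-x)/y)$ and $W_\psi f(z)=\langle f,\pi(z)\psi\rangle$, and let $\mathcal W_\psi\subset L^2(\C^+,\mu)$ be the range of $W_\psi$. As in \cite{AS}, $PSL(2,\mathbb R)$ acts projectively on $\W$ by
$$\tau_n^\alpha(g)F(z)=\Big(\frac{|cz+d|}{cz+d}\Big)^{2n+\alpha+1}F(gz),\qquad gz=\frac{az+b}{cz+d}.$$
Let $F_{k,z}$ be $W_{\psi_n^\alpha}(\pi(z)\psi_k^\alpha)$ divided by its norm. For each $z$, the \emph{weight vectors} $F_{k,z}$, $k\ge0$, form an orthonormal basis of $\W$ that diagonalizes the rotations about $z$. The vector $F_{n,z}$ is the normalized reproducing kernel.

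Throughout, $\Gamma$ is a Fuchsian group of finite covolume, $\Omega$ is a Dirichlet domain, $|\Omega|=\mu(\Omega)$, and $\Gamma_z$ is the stabilizer of $z$.

\begin{theorem}\label{thm:main}
Let $F=\sum_{k=0}^m a_kF_{k,z}\neq0$ and $\nu=\#\Gamma_z$. Let $q$ be the number of residue classes modulo $\nu$ that contain some $k$ with $a_k\ne0$. Then $\{\tau_n^\alpha(\gamma)F\}_{\gamma\in\Gamma}$ is
\begin{enumerate}
\item[(i)] complete in $\W$ if and only if $|\Omega|\le\frac q\nu\cdot\frac{4\pi}\alpha$;
\item[(ii)] a frame for $\W$ if and only if $\Omega$ is compact and $|\Omega|<\frac q\nu\cdot\frac{4\pi}\alpha$;
\item[(iii)] a Riesz sequence if and only if $q=\nu$ and $|\Omega|>\frac{4\pi}\alpha$.
\end{enumerate}
\end{theorem}

Unless $z$ is an elliptic fixed point, $q=\nu=1$, and the answer depends on neither $F$ nor $z$.

A set $\Lambda\subset\C^+$ is a \emph{uniqueness}, \emph{sampling} or \emph{interpolating} set for $\mathcal W_\psi$ if the wavelet system $\{\pi(\lambda)\psi\}_{\lambda\in\Lambda}$ is, respectively, complete, a frame or a Riesz sequence in $\mathcal H^2(\C^+)$.

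\begin{corollary}\label{cor:wav}
Let $n\ge0$, $\alpha>0$ and $\nu=\#\Gamma_z$. For the space $\W$, the orbit $\Gamma z$ is
\begin{enumerate}
\item[(i)] a uniqueness set if and only if $\nu|\Omega|\le4\pi/\alpha$;
\item[(ii)] sampling if and only if $\Omega$ is compact and $\nu|\Omega|<4\pi/\alpha$;
\item[(iii)] interpolating if and only if $\nu|\Omega|>4\pi/\alpha$.
\end{enumerate}
\end{corollary}

The $n$-th hyperbolic Landau level for the field strength $B>n+\frac12$ is $\W$ with $\alpha=2(B-n)-1$, see \cite{AS}. The corollary therefore applies to it, with threshold $2\pi/(B-n-\frac12)$.

Abreu and Speckbacher ask whether $\W$ has a set that is both sampling and interpolating when $n\ge1$. The answer is no, even among arbitrary sets. Let $\mathcal S_z$ be the Banach space of all $F=\sum_ka_kF_{k,z}$ with $\sum_k\sqrt{k+1}\,|a_k|<\infty$.

\begin{theorem}\label{thm:bl}
If $F\in\mathcal S_z$ and $(g_j)$ is any sequence in $PSL(2,\mathbb R)$, then $\{\tau_n^\alpha(g_j)F\}$ is not a Riesz basis of $\W$. In particular, no set is both sampling and interpolating for $\W$.
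\end{theorem}

The obstruction is a Fredholm index. It is close in spirit to the coarse index obstruction to localized Wannier bases of Ludewig and Thiang \cite{LT}. Combining the two theorems gives the following.

\begin{corollary}\label{cor:gen}
The set of $F\in\mathcal S_z$ for which $\{\tau_n^\alpha(\gamma)F\}_{\gamma\in\Gamma}$ is a frame is open and dense if $\Omega$ is compact and $|\Omega|<4\pi/\alpha$, and is empty otherwise. The set of $F\in\mathcal S_z$ for which it is a Riesz sequence is open and dense if $|\Omega|>4\pi/\alpha$, and is empty otherwise.
\end{corollary}

\begin{remark}
The threshold is written $2/\alpha$ in \cite{AS}. The difference is the factor $2\pi$ in Plancherel's formula. Also, some restriction on $F$ is needed for the strict inequalities and for the compactness of $\Omega$, although the latter is stated for all $F$ in \cite{AS}. Indeed, whenever $|\Omega|\le4\pi/\alpha$ some $F$ generates a Parseval frame, whether or not $\Omega$ is compact \cite{Bekka,RV}.
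\end{remark}

One might hope to extend Corollary~\ref{cor:wav} to all discrete sets, as Seip's theorems do for $n=0$. This is impossible for every $n\ge1$. Consider the hyperbolic lattices $\Lambda(a,b)=\{a^j(bk+i):j,k\in\mathbb Z\}$ with $a>1$ and $b>0$. For them $b\log a$ plays the role of $|\Omega|$: the set $\Lambda(a,b)$ is sampling for $\mathcal W_{\psi_0^\alpha}$ exactly when $b\log a<4\pi/\alpha$, and interpolating exactly when $b\log a>4\pi/\alpha$ \cite{SeipReg,Seip}.

\begin{theorem}\label{thm:counter}
Let $n\ge1$ and $\alpha_0>0$. There are $a,b$ with $b\log a<4\pi/\alpha_0$ such that $\Lambda(a,b)$ is interpolating for $\W$ for all $\alpha$ in a neighbourhood of $\alpha_0$.
\end{theorem}

Take $\Gamma$ cocompact and torsion free, $\alpha_0=4\pi/|\Omega|$, and $\alpha$ slightly smaller than $\alpha_0$. Then $\Gamma z$ is sampling for $\W$, while $\Lambda(a,b)$ is interpolating for the same space and has larger Beurling--Seip density. So no value of this density separates sampling sets from interpolating sets.

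Theorem~\ref{thm:main} and Corollary~\ref{cor:wav} are special cases of a result that allows several orbits and several conditions at each point.

\begin{theorem}\label{thm:jets}
Let $\Lambda\ne\emptyset$ be a finite union of $\Gamma$-orbits and let $m\in\mathbb N_0$. For $\lambda\in\Lambda$, let $E_\lambda$ be a nonzero subspace of $\operatorname{span}\{F_{0,\lambda},\dots,F_{m,\lambda}\}$, and assume that $\tau_n^\alpha(\gamma)E_{\gamma\lambda}=E_\lambda$ for all $\gamma\in\Gamma$. Put
$$\delta=\frac{\alpha|\Omega|}{4\pi},\qquad r=\sum_{\lambda\in\Gamma\backslash\Lambda}\frac{\dim E_\lambda}{\#\Gamma_\lambda}.$$
Then $TF=(P_{E_\lambda}F)_{\lambda\in\Lambda}$ defines a bounded operator from $\W$ to $\ell^2(E):=\bigoplus_\lambda E_\lambda$, and
\begin{enumerate}
\item[(i)] $T$ is injective if and only if $\delta\le r$;
\item[(ii)] $T$ has dense range if and only if $\delta\ge r$;
\item[(iii)] $T$ is bounded below if and only if $\Omega$ is compact and $\delta<r$;
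\item[(iv)] $T$ is onto if and only if $\delta>r$.
\end{enumerate}
\end{theorem}

Our proof gives no explicit frame bounds, and we do not treat the orthogonal sums of several Landau levels considered in \cite{AS}.

\section{Background}

From now on $s=\alpha+1>1$. We write $\varrho$ for the hyperbolic distance and $B(z,R)$ for hyperbolic balls. The letter $C$ denotes constants that may change from line to line.

\subsection{Laguerre wavelets and the Bergman space}

Let $\A$ be the space of holomorphic functions on $\C^+$ with $\|f\|^2=\int|f|^2y^sd\mu<\infty$. Its reproducing kernel is $K(w,z)=\frac\alpha{4\pi}\big(\frac{w-\bar z}{2i}\big)^{-s}$. For each $g\in PSL(2,\mathbb R)$, fix a representing matrix and a branch of $\log(cz+d)$. For real $t$ put
$$(f|_tg)(z)=(cz+d)^{-t}f(gz).$$
Then $(f|_tg)|_th=\sigma_t(g,h)f|_t(gh)$ with $|\sigma_t(g,h)|=1$, and $\tau(g)f:=f|_sg$ is unitary on $\A$.

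The map $\varphi_z(\zeta)=(z-\bar z\zeta)/(1-\zeta)$ sends the unit disc onto $\C^+$, and $0$ to $z$. Taylor's formula at $z$ gives the classical expansion
\begin{equation}\label{eq:taylor}
y^{s/2}(1-\zeta)^{-s}f(\varphi_z(\zeta))=\sum_{k\ge0}D_kf(z)\zeta^k,
\end{equation}
where
$$D_kf(z)=y^{s/2}\sum_{l=0}^k\binom{k+\alpha}{k-l}\frac{(2iy)^l}{l!}f^{(l)}(z).$$
Changing variables to $\zeta$, we find for every $z$ that
$$\|f\|^2=\sum_kc_k|D_kf(z)|^2,\qquad c_k=4\pi\int_0^1t^k(1-t)^{\alpha-1}dt\asymp(k+1)^{-\alpha}.$$
Hence $\langle f,e_{k,z}\rangle=\sqrt{c_k}\,D_kf(z)$ defines an orthonormal basis $\{e_{k,z}\}_{k\ge0}$ of $\A$. With $\epsilon=|cz+d|/(cz+d)$ one has $g\varphi_z(\zeta)=\varphi_{gz}(\epsilon^2\zeta)$, and \eqref{eq:taylor} yields
\begin{equation}\label{eq:cov}
D_k(\tau(g)f)(z)=\epsilon^{s+2k}D_kf(gz),\qquad \tau(g)e_{k,gz}=\epsilon^{s+2k}e_{k,z}.
\end{equation}

The Bergman transform $\mathcal Bf(z)=\frac1{2\pi}\int_0^\infty\widehat f(\xi)\xi^{\alpha/2}e^{iz\xi}d\xi$ is a multiple of a unitary map from $\mathcal H^2(\C^+)$ onto $\A$. Differentiation under the integral gives $W_{\psi_k^\alpha}=D_k\mathcal B$. So $\mathcal B\pi(z)\psi_k^\alpha$ is a positive multiple of $e_{k,z}$. Moreover, a multiple of $D_n$ is a unitary map $\A\to\W$ that takes $e_{k,z}$ to $F_{k,z}$ and, by \eqref{eq:cov}, takes $\tau$ to $\tau_n^\alpha$. \emph{We therefore work in $\A$, with $\tau$ and $e_{k,z}$ in place of $\tau_n^\alpha$ and $F_{k,z}$.}

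For $v\in\operatorname{span}\{e_{0,\lambda},\dots,e_{m,\lambda}\}$, the functional $\ell_v(f)=\langle f,v\rangle$ is a linear combination of $f(\lambda),\dots,f^{(m)}(\lambda)$. We use the same combination to define $\ell_v$ on holomorphic germs at $\lambda$, scalar or vector valued.

\subsection{Bessel bounds}

A family $(z_j)$ is \emph{relatively separated} if, for some $M$, every ball of radius $1$ contains $z_j$ for at most $M$ indices $j$. Finite unions of $\Gamma$-orbits have this property.

\begin{lemma}\label{lem:bessel}
Let $(z_j)$ be relatively separated, and define $R_k$ by $\tanh^2(R_k/2)=1-\frac1{k+2}$. There is $C=C(\alpha)$ such that
$$\sum_j|\langle f,e_{k,z_j}\rangle|^2\le CM(k+1)\int_{\bigcup_jB(z_j,R_k)}|f|^2y^sd\mu,\qquad f\in\A.$$
\end{lemma}

\begin{proof}
By \eqref{eq:taylor},
$$\int_{B(z,R_k)}|f|^2y^sd\mu\ge4\pi|D_kf(z)|^2\int_0^{1-\frac1{k+2}}t^k(1-t)^{\alpha-1}dt\ge C^{-1}|\langle f,e_{k,z}\rangle|^2.$$
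A ball of radius $R_k$ has area $4\pi(k+1)$, so no point lies in more than $CM(k+1)$ of the balls $B(z_j,R_k)$.
\end{proof}

For the family $(\gamma z)_{\gamma\in\Gamma}$ we may take
$$M=\#\{\gamma:\varrho(\gamma i,i)\le2+2\varrho(z,i)\}\le Ce^{2\varrho(z,i)}.$$
The case $k=0$ of the lemma then gives
\begin{equation}\label{eq:growth}
y^s\sum_{\gamma\in\Gamma}|(f|_s\gamma)(z)|^2\le Ce^{2\varrho(z,i)}\|f\|^2.
\end{equation}

\subsection{Von Neumann dimension}

We follow \cite{Jones,AS}. Suppose that $\Gamma$ acts projectively on a Hilbert space by unitaries $V_\gamma$, and that $Q$ is a projection whose conjugates $V_\gamma QV_\gamma^*$ are mutually orthogonal with sum $I$. A closed invariant subspace $H$ has dimension $\dim_\Gamma H=\tr(QP_HQ)$. This number vanishes only for $H=0$. It is multiplied by the index when $\Gamma$ is replaced by a subgroup of finite index. If $A:H\to H'$ is a bounded intertwining operator between two such subspaces of finite dimension, then
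\begin{equation}\label{eq:rank}
\dim_\Gamma\ker A-\dim_\Gamma\ker A^*=\dim_\Gamma H-\dim_\Gamma H'.
\end{equation}
Indeed, the partial isometry $J$ in the polar decomposition of $A$ intertwines the actions, so that in Hilbert--Schmidt norm
$$\|JQ\|_2^2=\sum_\gamma\|Q'JV_\gamma Q\|_2^2=\|Q'J\|_2^2.$$

We use three examples. For $\A\subset L^2(y^s\mu)$ and $Q=\chi_\Omega$,
$$\dim_\Gamma\A=\int_\Omega K(z,z)y^sd\mu=\delta.$$
The space $\ell^2(\Gamma)$, with twisted translations, has dimension $1$. Finally, if $\Gamma$ is torsion free, then $\ell^2(E)$ with $(V_\gamma v)_\lambda=\tau(\gamma)v_{\gamma\lambda}$ has dimension $r$, and $T\tau(\gamma)=V_\gamma T$.

\subsection{Forms with values in an ultrapower}

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Let $\V$ be the Hilbert space of bounded sequences $(u_j)$ in $\ell^2(\Gamma)$, with norm $\lim_{\mathcal U}\|u_j\|$, modulo the sequences of norm zero. Bounded operators on $\ell^2(\Gamma)$ act termwise on $\V$, with the same norm. By Cauchy's estimates, a locally uniformly bounded sequence of holomorphic $\ell^2(\Gamma)$-valued functions defines a holomorphic $\V$-valued function, whose derivatives are computed termwise.

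Given $t\in\mathbb R$, define unitaries $U_\eta$, $\eta\in\Gamma$, by $(U_\eta u)_\gamma=\sigma_t(\gamma,\eta)u_{\gamma\eta}$. For any function $f$ on $\C^+$, the vector $\mathbf f=(f|_t\gamma)_{\gamma\in\Gamma}$ satisfies $\mathbf f|_t\eta=U_\eta\mathbf f$.

A \emph{tempered form of weight $t$} is a meromorphic function $\Phi:\C^+\to\V$, with poles contained in a finite union $\Lambda$ of orbits, such that $\Phi|_t\eta=U_\eta\Phi$ for all $\eta\in\Gamma$ and
\begin{equation}\label{eq:moderate}
y^{t/2}\|\Phi(z)\|\le Ce^{C\varrho(z,i)}\qquad\text{whenever }\varrho(z,\Lambda)\ge1.
\end{equation}
Its Wronskians are the meromorphic functions
$$\Wr_N=\Phi\wedge\Phi'\wedge\dots\wedge\Phi^{(N-1)}$$
with values in the Hilbert space $\bigwedge^N\V$.

\section{Proof of the main results}

In Sections \ref{sec:pl}--\ref{sec:int} we assume that $\Gamma$ is torsion free.

\subsection{A Pl\"ucker inequality}\label{sec:pl}

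\begin{proposition}\label{prop:pl}
Let $\Phi\not\equiv0$ be a tempered form of weight $t$. Then, for every $N\ge1$, we have $\Wr_N\not\equiv0$ and
$$\sum_{p\in\Gamma\backslash\C^+}\ord_p\Wr_N\le N\,\frac{(t-1)|\Omega|}{4\pi}.$$
\end{proposition}

\begin{proof}
Fix $N$ with $\Wr_N\not\equiv0$. We prove the inequality for this $N$ and show that $\Wr_{N+1}\not\equiv0$. Since $\Wr_1=\Phi$, the proposition then follows by induction. Pointwise computations are made off the discrete invariant set $S$ formed by the poles of $\Phi$ and the zeros of $\Wr_N$. We write $o_p=\ord_p\Wr_N$.

\emph{Step 1: the osculating spaces.} Let $A(z):\C^N\to\V$ have columns $\Phi,\dots,\Phi^{(N-1)}$. Put $G=A^*A$, so that $\|\Wr_N\|^2=\det G$, and let $P=AG^{-1}A^*$ be the projection onto the range of $A$. Differentiation gives $\partial P=(I-P)A'G^{-1}A^*$ and
$$\kappa:=\partial\bar\partial\log\det G=\tr\big(G^{-1}A'^*(I-P)A'\big)=\|\partial P\|_2^2.$$
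Only the last column of $(I-P)A'$ can be nonzero. Hence \emph{$\partial P$ has rank at most one, and its trace norm equals $\sqrt\kappa$.}

By the chain rule, the Wronskian of $\Phi|_tg$ is $\Wr_N|_wg$, where $w=Nt+N(N-1)$. Therefore
$$u=\log\big(y^w\|\Wr_N\|^2\big)$$
is $\Gamma$-invariant. Likewise $P(\eta z)=U_\eta P(z)U_\eta^{-1}$ for $\eta\in\Gamma$.

\emph{Step 2: a bounded primitive of the area form.} Let $\beta(z)$ be the diagonal operator on $\ell^2(\Gamma)$ whose entry at $\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)$ is
$$\bar\partial\log\im(\gamma z)=\frac i{2y}-\frac c{c\bar z+d}=\frac i{2y}\cdot\frac{cz+d}{c\bar z+d}.$$
The entries $c/(c\bar z+d)$ are antiholomorphic and bounded by $1/y$. So $\beta$ is smooth in operator norm, and on $\ell^2(\Gamma)$ as well as on $\V$,
$$\|\beta\|=\frac1{2y},\qquad\partial\beta=-\frac1{4y^2}I,\qquad\overline{\eta'(z)}\,\beta(\eta z)=U_\eta\beta(z)U_\eta^{-1}.$$
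Put $b=\tr(P\beta)$. Then the form $b\,d\bar z$ is $\Gamma$-invariant, $|b|\le N/(2y)$, and
\begin{equation}\label{eq:db}
\partial b=\tr(\partial P\,\beta)-\frac N{4y^2},\qquad|\tr(\partial P\,\beta)|\le\frac{\sqrt\kappa}{2y}.
\end{equation}
Set $\omega=\bar\partial u-2Nb$. Since $\partial\bar\partial u=\kappa-w/(4y^2)$, we obtain
\begin{equation}\label{eq:point}
\begin{split}
\operatorname{Re}\partial\omega&\ge\kappa-\frac{N\sqrt\kappa}y+\frac{2N^2-w}{4y^2}\\
&=\Big(\sqrt\kappa-\frac N{2y}\Big)^2-\frac{N(t-1)}{4y^2}\ge-\frac{N(t-1)}{4y^2}.
\end{split}
\end{equation}

\emph{Step 3: integration.} At each cusp of $X=\Gamma\backslash\C^+$, use a M\"obius coordinate in which the cusp is at $\infty$ and its stabilizer is generated by $z\mapsto z+1$. For large $Y$, let $X_Y$ be the compact surface obtained by removing the regions $y>Y$. If $X$ is compact, then $X_Y=X$ and the cusp terms below are absent. Let
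$$h(Y)=\sum_{\text{cusps}}\int_0^1u(x+iY)\,dx.$$
The singularities of $u$ are logarithmic, so $h$ is continuous. It is continuously differentiable except at the discrete set of heights for which $\partial X_Y$ meets $S$. By \eqref{eq:moderate} and Cauchy's estimates, $h(Y)\le C\log Y$. Hence there are non-exceptional heights $Y_j\to\infty$ with $\limsup h'(Y_j)\le0$.

Apply Stokes' theorem, in the form $\int_D\partial\omega\,dxdy=\frac i2\oint_{\partial D}\omega\,d\bar z$, to $X_Y$ with small discs around the points of $S$ removed. Near $p\in S$ we have $\omega=o_p/(\bar z-\bar p)+O(1)$, so the circle around $p$ contributes $-\pi o_p$ in the limit. The horocycles contribute
$$\frac1{2i}\sum_{\text{cusps}}\int_0^1\omega(x+iY)\,dx=\frac14h'(Y)+O(1/Y).$$
By \eqref{eq:point},
$$\pi\sum_{p\in X_Y}o_p\le\frac{N(t-1)}4\mu(X_Y)+\frac14h'(Y)+O(1/Y).$$
Only finitely many $o_p$ are negative. Taking $Y=Y_j\to\infty$ proves the inequality.

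\emph{Step 4: the next Wronskian.} If $\Wr_{N+1}\equiv0$, then $(I-P)A'=0$, so $\partial P=0$, and $\partial b=-N/(4y^2)$ by \eqref{eq:db}. Apply Stokes' theorem to $b\,d\bar z$ on the same domains. The small circles contribute nothing in the limit, because $b$ is locally bounded. We get $N\mu(X_Y)/4=O(1/Y)$, which is absurd.
\end{proof}

\subsection{Orders of Wronskians}

The next lemma is the classical computation of ramification weights. Part (a) with $e=1$ is the multiplicity lemma of \cite{Lem}.

\begin{lemma}\label{lem:ord}
Let $\Phi$ be a meromorphic $\V$-valued germ at $\lambda$, and let $e=\dim E_\lambda$ and $N>m$.
\begin{enumerate}
\item[(a)] If $\Phi$ is holomorphic and $\ell_v(\Phi)=0$ for all $v\in E_\lambda$, then $\ord_\lambda\Wr_N\ge e(N-m)$.
\item[(b)] If the principal parts of the functions $\langle\Phi,\xi\rangle$, $\xi\in\V$, lie in a fixed $e$-dimensional space of principal parts of order at most $m+1$, then $\ord_\lambda\Wr_N\ge-e(N+m+1)$.
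\end{enumerate}
\end{lemma}

\begin{proof}
Pairing $\Wr_N$ with $\xi_1\wedge\dots\wedge\xi_N$ gives the ordinary Wronskian of the functions $\langle\Phi,\xi_l\rangle$. So it suffices to treat $N$ linearly independent scalar germs satisfying the hypothesis. Their span has a basis with distinct orders $k_1,\dots,k_N$, and the Wronskian has order at least $\sum k_l-\binom N2$.

In case (a), the orders of the germs annihilated by all $\ell_v$ are the nonnegative integers with $e$ values in $[0,m]$ omitted. Thus
$$\sum k_l\ge\binom{N+e}2-em\ge\binom N2+e(N-m).$$
In case (b), at most $e$ of the $k_l$ are negative, and all are at least $-m-1$. Thus
$$\sum k_l\ge\binom{N-e}2-e(m+1)\ge\binom N2-e(N+m+1).\qedhere$$
\end{proof}

\subsection{Sampling}

The operator $T$ is bounded by Lemma~\ref{lem:bessel}.

\begin{proposition}\label{prop:samp}
If $\ker T\ne0$, or if $\Omega$ is compact and $T$ is not bounded below, then $r\le\delta$.
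\end{proposition}

\begin{proof}
Choose unit vectors $f_j\in\A$ with $Tf_j\to0$, taking a constant sequence in the first case. By \eqref{eq:growth}, the functions $\mathbf f_j=(f_j|_s\gamma)_\gamma$ define a holomorphic tempered form $\Phi$ of weight $s$.

In the first case it is clear that $\Phi\not\equiv0$. In the second, $\int_\Omega\|\mathbf f_j\|^2y^sd\mu=1$, so there are $z_j\in\Omega$ with $\|\mathbf f_j(z_j)\|\ge C^{-1}$. The $\mathbf f_j$ are equicontinuous on the compact set $\Omega$. Hence $\Phi$ does not vanish at $\lim_{\mathcal U}z_j$.

For $v\in E_\lambda$, the entries of $\ell_v(\mathbf f_j)$ are $\langle f_j,\tau(\gamma)^*v\rangle$, and $\tau(\gamma)^*v\in E_{\gamma\lambda}$. So $\|\ell_v(\mathbf f_j)\|\le\|v\|\,\|Tf_j\|$, and $\ell_v(\Phi)=0$. Lemma~\ref{lem:ord}(a) and Proposition~\ref{prop:pl} give $r(N-m)\le N\delta$ for all $N>m$. Let $N\to\infty$.
\end{proof}

\subsection{Interpolation}\label{sec:int}

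\begin{proposition}\label{prop:int}
If $T^*$ is not bounded below, then $\delta\le r$.
\end{proposition}

\begin{proof}
We construct a tempered form of the dual weight $2-s$ with poles on $\Lambda$.

\emph{Step 1: the weighted Cauchy kernel.} Using the principal branch, put
$$H(z,w)=\frac1{w-z}\Big(\frac{z-\bar z}{w-\bar z}\Big)^{s-1}.$$
This kernel is holomorphic in $w\ne z$, and $H(z,w)-(w-z)^{-1}$ is smooth across the diagonal. Direct computation gives, for $w\neq z$,
\begin{gather*}
H(gz,gw)=(cz+d)^{2-s}(cw+d)^sH(z,w),\\
\bar\partial_zH(z,w)=\pi y^{s-2}K(w,z),\\
y^{1-s/2}(\im w)^{s/2}|H(z,w)|=\frac1{2\sinh(\varrho/2)\cosh^{s-1}(\varrho/2)},
\end{gather*}
where $\varrho=\varrho(z,w)$. For $v\in E_\lambda$ and $z\ne\lambda$, let
$$H_v(z)=\ell_v(H(z,\cdot)),\qquad p_v(z)=\ell_v\big((\cdot-z)^{-1}\big).$$
The map $v\mapsto p_v$ is conjugate linear and injective, and $p_v$ is a principal part at $\lambda$ of order at most $m+1$. The difference $H_v-p_v$ is smooth at $\lambda$. The three identities above, together with Cauchy's estimates in \eqref{eq:taylor}, give
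\begin{gather}
H_v|_{2-s}\gamma=H_{\tau(\gamma)v},\qquad\bar\partial H_v(z)=\pi y^{s-2}\,\overline{v(z)},\label{eq:H1}\\
y^{1-s/2}|H_v(z)|\le C_\varepsilon\|v\|e^{-s\varrho(z,\lambda)/2}\qquad\text{if }\varrho(z,\lambda)\ge\varepsilon.\label{eq:H2}
\end{gather}

\emph{Step 2: approximate forms.} Choose unit vectors $v_j=(v_{j,\lambda})\in\ell^2(E)$ such that $h_j=T^*v_j=\sum_\lambda v_{j,\lambda}$ tends to $0$ in $\A$. Put
$$g_j=\sum_{\lambda\in\Lambda}H_{v_{j,\lambda}},\qquad\mathbf g_j=(g_j|_{2-s}\gamma)_\gamma,\qquad\mathbf h_j=(h_j|_s\gamma)_\gamma.$$
Since $s>1$, we have $\sum_\lambda e^{-s\varrho(z,\lambda)}<\infty$, and the series for $g_j$ converges locally uniformly off $\Lambda$.

The matrix $(e^{-s\varrho(\gamma i,\lambda)/2})_{\gamma,\lambda}$ is bounded from $\ell^2(\Lambda)$ to $\ell^2(\Gamma)$. This follows from Schur's test with the weight $(\im w)^{1/2}$. Indeed, sums over separated sets are dominated by the corresponding integrals, and
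$$\int_{\C^+}e^{-s\varrho(z,w)/2}(\im w)^{1/2}d\mu(w)=Cy^{1/2},$$
with $C\le C'\int_0^\infty t^{(s-3)/2}(1+t)^{1-s}dt<\infty$. Since $\varrho(\gamma z,\lambda)\ge\varrho(\gamma i,\lambda)-\varrho(z,i)$, the bound \eqref{eq:H2} now gives
\begin{equation}\label{eq:gbound}
y^{1-s/2}\|\mathbf g_j(z)\|\le C_\varepsilon e^{s\varrho(z,i)/2}\qquad\text{if }\varrho(z,\Lambda)\ge\varepsilon.
\end{equation}
So the $\mathbf g_j$ define a function $\Phi:\C^+\setminus\Lambda\to\V$ that obeys the transformation law of weight $2-s$ and the bound \eqref{eq:moderate}.

\emph{Step 3: $\Phi$ is meromorphic and nonzero.} By \eqref{eq:H1}, $\bar\partial\mathbf g_j=\pi y^{s-2}\,\overline{\mathbf h_j}$ off $\Lambda$. By \eqref{eq:growth}, the right side tends to $0$ in $\ell^2(\Gamma)$, locally uniformly on $\C^+$.

Let $D\subset\C^+$ be a closed disc that meets $\Lambda$ at most in its centre $\lambda$. If $\lambda\notin\Lambda$, put $\mathbf p_j=0$. Otherwise choose an orthonormal basis $v^1,\dots,v^e$ of $E_\lambda$ and put
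$$\mathbf p_j=\sum_{l=1}^e p_{v^l}\,\mathbf a_j^{\lambda,l},\qquad\mathbf a_j^{\lambda,l}=\big(\langle v^l,\tau(\gamma)v_{j,\gamma\lambda}\rangle\big)_{\gamma\in\Gamma}.$$
By \eqref{eq:H1}, the entries of $\mathbf g_j-\mathbf p_j$ are smooth on $D$ and have the same $\bar\partial$-derivatives as above. By \eqref{eq:gbound}, $\mathbf g_j-\mathbf p_j$ is bounded on $\partial D$, uniformly in $j$. The Cauchy--Pompeiu formula writes it as a Cauchy integral over $\partial D$ plus an area integral. The Cauchy integrals are holomorphic and locally uniformly bounded inside $D$. The area integrals tend to $0$ uniformly.

Hence $\Phi$ is meromorphic, and its principal part at $\lambda\in\Lambda$ is $\sum_lp_{v^l}\mathbf a^{\lambda,l}$, where $\mathbf a^{\lambda,l}\in\V$ is the class of $(\mathbf a_j^{\lambda,l})_j$. Since
$$\sum_{\lambda\in\Gamma\backslash\Lambda}\sum_l\|\mathbf a^{\lambda,l}\|^2=\lim_{\mathcal U}\|v_j\|^2=1,$$
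the form $\Phi$ has a pole, and so $\Phi\not\equiv0$.

Lemma~\ref{lem:ord}(b) and Proposition~\ref{prop:pl} with $t=2-s$ give
$$-r(N+m+1)\le-N\delta\qquad\text{for all }N>m.$$
Let $N\to\infty$.
\end{proof}

\subsection{The index obstruction}

\begin{lemma}\label{lem:index}
Let $(z_j)_{j\in\mathbb N}$ be relatively separated. Let $v_j=\sum_ka_{jk}e_{k,z_j}$, where $|a_{jk}|\le a_k$ and $\sum_k\sqrt{k+1}\,a_k<\infty$. Define $Af=(\langle f,v_j\rangle)_j$. Then:
\begin{enumerate}
\item[(a)] $A:\A\to\ell^2$ is bounded, with $\|A\|\le C\sum_k\sqrt{k+1}\,a_k$;
\item[(b)] if there are points arbitrarily far from all the $z_j$, then $A$ is not bounded below;
\item[(c)] $A$ is not invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_kf=(\langle f,e_{k,z_j}\rangle)_j$. By Lemma~\ref{lem:bessel}, $\|T_k\|\le C\sqrt{k+1}$. So $A=\sum_k\operatorname{diag}_j(\overline{a_{jk}})T_k$ converges in norm, which gives (a). The same lemma shows that $T_ke_{0,w}\to0$ for each $k$ as $\inf_j\varrho(w,z_j)\to\infty$, which gives (b).

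For (c), let $\theta(w)=(w-i)/(w+i)$, and let $M_\theta$ be multiplication by $\theta$ on $\A$. It is injective with range $\{f:f(i)=0\}$, so it has Fredholm index $-1$. Since $|\theta(z_j)|\to1$, the diagonal operator $Z=\operatorname{diag}(\theta(z_j))$ is Fredholm of index $0$.

The map $\theta\circ\varphi_z$ is an automorphism of the disc. Its Taylor coefficients therefore satisfy $\theta_0(z)=\theta(z)$ and $|\theta_l(z)|\le1-|\theta(z)|^2$ for $l\ge1$. By \eqref{eq:taylor},
$$T_kM_\theta-ZT_k=\sum_{l=1}^k\sqrt{c_k/c_{k-l}}\;\operatorname{diag}_j(\theta_l(z_j))\,T_{k-l},$$
and this operator is compact. Hence $AM_\theta-ZA$ is compact. If $A$ were invertible, $M_\theta$ and $Z$ would have the same index.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:jets}}

By Selberg's lemma, $\Gamma$ has a torsion-free subgroup of finite index. Passing to it leaves $T$ and cocompactness unchanged, and multiplies both $\delta$ and $r$ by the index. So we may assume that $\Gamma$ is torsion free. By \eqref{eq:rank},
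\begin{equation}\label{eq:rn}
\dim_\Gamma\ker T-\dim_\Gamma\ker T^*=\delta-r.
\end{equation}

(i) If $\delta>r$, then $\ker T\ne0$ by \eqref{eq:rn}. Conversely, suppose that $\ker T\ne0$. The group $\Gamma$ is a free group or a surface group and maps onto $\mathbb Z$. So it has a subgroup $\Gamma'$ of finite index $l$ with $l\dim_\Gamma\ker T>1$. Add to $\Lambda$ one new $\Gamma'$-orbit, with $E_\lambda=\C e_{0,\lambda}$ at the new points, and let $T'$ be the resulting operator. Applying \eqref{eq:rank} to the evaluation map from $\ker T$ to the new orbit gives
$$\dim_{\Gamma'}\ker T'\ge l\dim_\Gamma\ker T-1>0.$$
Proposition~\ref{prop:samp}, applied to $\Gamma'$ and $T'$, gives $lr+1\le l\delta$. Thus $\delta>r$.

(ii) If $\delta>r$, then $T^*$ is bounded below by Proposition~\ref{prop:int}. If $\delta\le r$, then (i) and \eqref{eq:rn} give $\dim_\Gamma\ker T^*=r-\delta$.

(iii), (iv) Sufficiency follows from Propositions \ref{prop:samp} and \ref{prop:int}. For necessity, choose an orthonormal basis in each $E_\lambda$, so that $T$ has the form considered in Lemma~\ref{lem:index}. If $\Omega$ is not compact, there are points in a cusp arbitrarily far from $\Lambda$, and $T$ is not bounded below. By (i) and (ii), it remains to exclude $\delta=r$. In that case $T$ is injective with dense range. If it were bounded below or onto, it would be invertible, contrary to Lemma~\ref{lem:index}(c). \qed

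\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:wav}}

Let $\Lambda=\Gamma z$. Put $E_z=\operatorname{span}\{\tau(\eta)F:\eta\in\Gamma_z\}$ and $E_{\gamma^{-1}z}=\tau(\gamma)E_z$. By \eqref{eq:cov}, a generator of the cyclic group $\Gamma_z$ multiplies $e_{k,z}$ by a fixed constant times $\epsilon^{2k}$, where $\epsilon^2$ is a primitive $\nu$-th root of unity. Hence $\dim E_z=q$ and $r=q/\nu$.

For each $\lambda\in\Lambda$, the $\nu$ vectors $\tau(\gamma)F$ with $\gamma^{-1}z=\lambda$ span $E_\lambda$. Up to unimodular factors, they are the image of $\{\tau(\eta)F\}_{\eta\in\Gamma_z}$ under a unitary map. Therefore
$$\sum_{\gamma\in\Gamma}|\langle f,\tau(\gamma)F\rangle|^2\asymp\|Tf\|^2,$$
and parts (i) and (ii) of Theorem~\ref{thm:main} follow from Theorem~\ref{thm:jets}. If $q<\nu$, the system is linearly dependent. If $q=\nu$, these vectors form bases of the spaces $E_\lambda$ with uniform Riesz bounds. The system is then a Riesz sequence exactly when $T$ is onto, which gives (iii).

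For the corollary, apply Theorem~\ref{thm:jets} with $E_\lambda=\C e_{n,\lambda}$ and $r=1/\nu$. \qed

\subsection{Proof of Theorem~\ref{thm:bl} and Corollary~\ref{cor:gen}}

Suppose that $\{\tau(g_j)F\}$ is a Riesz basis, and put $z_j=g_j^{-1}z$. Choose $k$ with $a_k\ne0$. By \eqref{eq:cov},
$$|\langle\tau(g_j)F,e_{k,w}\rangle|=\sqrt{c_k}\,|D_kF(g_jw)|.$$
Since $D_kF$ is continuous, there is $\varepsilon>0$ such that this is at least $|a_k|/2$ whenever $\varrho(w,z_j)<\varepsilon$. The Bessel bound, tested on the vectors $e_{k,w}$, now shows that $(z_j)$ is relatively separated. By \eqref{eq:cov} again, the coefficients of $\tau(g_j)F$ in the basis $\{e_{l,z_j}\}_l$ have moduli $|a_l|$. This contradicts Lemma~\ref{lem:index}(c). The last assertion of the theorem is the case $F=e_{n,z}$.

For the corollary, let $F\in\mathcal S_z$. The analysis operator $A_F:\A\to\ell^2(\Gamma)$ of the system intertwines $\tau$ with twisted translations. By \eqref{eq:rank}, a frame requires $\delta\le1$ and a Riesz sequence requires $\delta\ge1$. If $\delta=1$, either one would be a Riesz basis, which we have excluded. A frame also requires $\Omega$ to be compact, by Lemma~\ref{lem:index}(b). Both sets are open, because $\|A_F\|\le C\|F\|_{\mathcal S_z}$. Finally, the finite sums with $a_0\cdots a_{\nu-1}\ne0$ are dense in $\mathcal S_z$, and Theorem~\ref{thm:main} applies to them with $q=\nu$. \qed

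\subsection{Proof of Theorem~\ref{thm:counter}}

Let $a\ge4$ be large, and put
$$\Delta=1+\frac{\alpha_0}2\log a,\qquad b=\frac{2\pi}\Delta.$$
Then $b\log a<4\pi/\alpha_0$. Let $|\alpha-\alpha_0|\le\min\{\alpha_0/2,1/\log a\}$ and $\psi=\psi_n^\alpha$. There are constants $M\ge n$ and $C$, depending only on $n$ and $\alpha_0$, such that
\begin{align*}
|\widehat\psi(\xi)|&\ge C^{-1}\xi^{n+\alpha/2}e^{-\xi}&&(\xi\ge M),\\
|\widehat\psi(\xi)|&\le C\min\{\xi^{\alpha/2},e^{-\xi/2}\}&&(\xi>0).
\end{align*}
Let $I=[M,M+\Delta)$ and $q_l=\sup_{\xi\in I}|\widehat\psi(a^l\xi)/\widehat\psi(\xi)|$. The function $\xi^{-n}e^\xi$ increases on $I$, and $e^\Delta\le Ca^{\alpha/2}$. Hence
$$q_l\le Ca^{(l+1)\alpha/2}\Delta^{-n}\quad(l<0),\qquad q_l\le Ce^{-a^l/4}\quad(l>0).$$
Since $n\ge1$, we can fix $a$ so large that
$$\sum_{l\ne0}\lceil a^l\rceil^{1/2}q_l\le\frac12$$
and that the intervals $a^{-j}I$, $j\in\mathbb Z$, are disjoint.

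Let $f=\sum_{j,k}c_{jk}\pi(a^j(bk+i))\psi$ be a finite sum. Put $h_j(\xi)=\sum_kc_{jk}e^{-ibk\xi}$, which has period $\Delta$. Then $\widehat f(\xi)=\sum_ja^{j/2}h_j(a^j\xi)\widehat\psi(a^j\xi)$. So for $\xi\in I$,
$$G_j(\xi):=\frac{a^{-j/2}\widehat f(a^{-j}\xi)}{\widehat\psi(\xi)}=\sum_{l\in\mathbb Z}a^{l/2}h_{j+l}(a^l\xi)\frac{\widehat\psi(a^l\xi)}{\widehat\psi(\xi)}.$$
Regard both sides as elements of $\ell^2(\mathbb Z;L^2(I))$. The term $l=0$ has norm $\sqrt\Delta\,\|c\|$. The interval $a^lI$ is covered by $\lceil a^l\rceil$ periods, so the $l$-th term has norm at most $\lceil a^l\rceil^{1/2}q_l\sqrt\Delta\,\|c\|$. Consequently
$$\frac\Delta4\|c\|^2\le\sum_j\|G_j\|_{L^2(I)}^2\le\sup_I|\widehat\psi|^{-2}\sum_j\int_{a^{-j}I}|\widehat f|^2\le2\pi\sup_I|\widehat\psi|^{-2}\,\|f\|^2.$$
This is the lower Riesz bound. The upper bound follows from Lemma~\ref{lem:bessel}, since $\Lambda(a,b)$ is separated. \qed

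\end{document}
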